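\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{maintheorem}{Theorem}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{question}[subsection]{Question}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\pair}[1]{\langle #1\rangle}

\begin{document}

\title{On Coxeter systems arising as\\ Weyl groups of Tits systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Tits, the Weyl group of a Tits system has no parabolic
subgroup of type $H_3$. We prove that a Coxeter system, of finite or
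infinite rank, is the Weyl group of a Tits system whenever it avoids $H_3$
and six hyperbolic triangle groups. This applies in particular to every
Coxeter graph with no label $5$ or $7$. The main step is an amalgamation
theorem for a class of buildings made from Kac--Moody coordinates and
sparse generalized polygons.
\end{abstract}

\maketitle

\section*{Introduction}

The root systems of Kac--Moody groups have counterparts for all Coxeter
groups. Dyer \cite{Dy} describes these both abstractly and by means of
possibly non-integral generalized Cartan matrices, and extends to them, in
arbitrary rank, the conjugacy theorem for root bases. We consider whether
the groups have counterparts too. If a group has a Tits system ($BN$-pair)
with Weyl group $(W,S)$, the half-apartments in an apartment of its
building form the abstract root system of $(W,S)$. Which Coxeter systems
occur in this way?

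Moody and Teo \cite{MT} showed that those with all labels in
$\{2,3,4,6,\infty\}$ occur, and twisted Kac--Moody groups \cite{He} give
some examples with label $8$. Tits \cite{T1} settled the finite case: all
dihedral groups occur, while $H_3$ and $H_4$ do not. It follows that no
Coxeter graph containing $H_3$ occurs. Ronan \cite{R1} and Ronan and Tits
\cite{RT} construct thick buildings of very general types, but their
constructions do not supply a strongly transitive group.

Write $[p,q]$ for the Coxeter graph on three generators $r,s,t$ with
$m_{rs}=p$, $m_{st}=q$ and $m_{rt}=2$; thus $H_3=[3,5]$. Consider the
following condition on a Coxeter system $(W,S)$.
\begin{enumerate}
\item[$(*)$] No three elements of $S$ span one of the graphs
\[ [3,5],\quad [4,5],\quad [5,5],\quad [6,5],\quad [7,5],\quad
   [3,7],\quad [7,7]. \]
\end{enumerate}

\begin{maintheorem}\label{main}
Let $(W,S)$ be a Coxeter system, of any rank, satisfying $(*)$.
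\begin{enumerate}
\item[(a)] $(W,S)$ is the Weyl group of a Tits system.
\item[(b)] If $S$ is finite, there is a thick building $\Delta$ of type
$(W,S)$ whose type-preserving automorphism group is transitive on the set
of all isometric embeddings $W\to\Delta$.
\end{enumerate}
\end{maintheorem}

In particular, every Coxeter system with no label $5$ or $7$ is a Weyl
group. The theorem falls short of a classification. The six hyperbolic
graphs in $(*)$ are excluded because of our method, and are themselves
types of Tits systems (see \ref{rem}). We leave open the $H_3$-free graphs
which contain both one of these six and a subgraph $A_3$ or $B_3$.

The difficulty is that two kinds of residue must coexist. Irreducible
spherical residues of rank at least three are necessarily algebraic,
whereas polygons with non-crystallographic label generally have to be
built by free choices. In a graph such as
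\[ \bullet\overset{9}{\text{------}}\bullet\text{------}\bullet
   \text{------}\bullet\overset{9}{\text{------}}\bullet \]
the choices for two commuting polygons are tied together by the projective
spaces between them. We handle this by writing the constraints as a tensor
product of linear systems, one for each polygon, and by using polygons so
sparse that these systems can always be solved. The resulting buildings
can be amalgamated along arbitrary apartments (Theorem \ref{amalg}), and
Theorem \ref{main} follows by compactness.

Several ingredients are borrowed. Constructing a building outwards from a
chamber, with Kac--Moody coordinates on the panels, is the method of
\cite{R1,RT}. Free completion of polygons is from \cite{T1}. Sparsity is
measured by the Hrushovski-type predimension used by Tent \cite{Te} to
construct homogeneous polygons. Deducing homogeneity from amalgamation is
standard in model theory \cite{Ho}. Finally, a root system with
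non-integral Cartan matrix, as in \cite[Section 2]{Dy}, serves to put two
buildings in general position along an apartment.

Section 1 contains a lemma on descent sets and fixes notation for the
groups we use. Section 2 introduces coordinate systems, called charts, and
shows that every chart extends to a building. Section 3 compares charts
based at different chambers and proves the main results. Appendix A treats
sparse graphs and Appendix B gives the compactness argument; neither
depends on the body of the paper. For standard facts on buildings we refer
to \cite{AB,R2}.

\section{Root systems and unipotent groups}

\subsection{}\label{conv}
Unless otherwise stated, $S$ is finite and satisfies $(*)$. Let $l$ be the
length function, and put $D(w)=\{r\in S\mid l(wr)<l(w)\}$. Call $r,s\in S$
\emph{compatible} if $m_{rs}\in\{1,2,3,4,6\}$, and let $S_r$ be the set of
generators compatible with $r$. A \emph{free pair} is a pair $E=\{s,t\}$
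of incompatible generators with $m=m_{st}$ finite. Put $\theta_E=3$ if
$m\in\{5,7\}$ and $\theta_E=4$ if $m\geq 8$. Then $m\geq\theta_E+2$, and
$m\geq\theta_E+4$ unless $m=5$.

The \emph{depth} $d_E(w)$ is $l(w)-l(x)$, where $x$ is the shortest
element of $wW_E$. We say that $E$ is \emph{deep} at $w$ if
$d_E(w)\geq\theta_E$. This is the case if $E\subseteq D(w)$.

\begin{lemma}\label{deep}
Let $w\in W$.
\begin{enumerate}
\item[(a)] If $r,z\in D(w)$ are distinct, then $z\in D(wr)$.
\item[(b)] If $E$ is deep at $w$, each $z\in D(w)\setminus E$ commutes
with both elements of $E$.
\item[(c)] Distinct free pairs which are deep at $w$ are disjoint and
commute.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the $\alpha_r$ are the unit simple roots of the standard
reflection representation. Part (a) holds because $wr\alpha_z$ is the sum
of $w\alpha_z$ and a non-negative multiple of $w\alpha_r$.

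For (b), suppose that $z$ does not commute with $E=\{s,t\}$, and write
$m=m_{st}$, $\theta=\theta_E$. By (a) we may assume that $w=xy$, with $x$
shortest in $wW_E$ and $y\in W_E$ of length $\theta$. Say $y$ begins with
$r$ and ends with $t$. With $[k]=\sin(k\pi/m)/\sin(\pi/m)$ we have
$-y^{-1}\alpha_r=[\theta]\alpha_t+[\theta-1]\alpha_s$, so
\[ \kappa:=(y\alpha_z,\alpha_r)
   =[\theta]\cos(\pi/m_{zt})+[\theta-1]\cos(\pi/m_{zs}). \]
If $m\geq8$, then $[4]\geq[3]>2$ and the sum of the two cosines is at
least $1/2$. If $m\in\{5,7\}$, then $[2],[3]>3/2$, and the sum of the
cosines is at least $1/\sqrt2$ since $[3,m]$ is excluded. So
$\kappa\geq1$. The positive roots $\beta=y\alpha_z$ and
$r\beta=\beta-2\kappa\alpha_r$ are both made negative by $x$, and
$(\beta,r\beta)=1-2\kappa^2\leq-1$. Infinitely many roots are therefore
non-negative combinations of $\beta$ and $r\beta$. All of these are made
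negative by $x$, which is absurd.

For (c), suppose first that $E$ and $E'=\{s',t'\}$ are disjoint, with
$t'\in D(w)$. By (b), $t'$ commutes with $E$. Hence $E$ is deep at $wt'$,
and $s'\in D(wt')$ commutes with $E$ as well.

Now suppose that $E=\{s,t\}$ and $E'=\{s',t\}$. By (b), $s,s'\notin D(w)$.
So $t\in D(w)$, and $v=wt$ has descents $s,s'$. The element $vs$ has
descents $t$ and, by (a), $s'$. Thus $E'$ is deep at both $vss'$ and
$vst$, and by (b) neither has $s$ as a descent. The first fact gives
$m_{ss'}=2$. The second gives $d_E(w)=3$, so $m_{st}\in\{5,7\}$. By
symmetry $m_{s't}\in\{5,7\}$, contrary to $(*)$.
\end{proof}

\subsection{}\label{groups}
Fix a generalized Cartan matrix $(a_{rs})_{r,s\in S}$ with
$a_{rs}a_{sr}=4\cos^2(\pi/m_{rs})$ if $r,s$ are compatible, and $a_{rs}=0$
otherwise. Let $K$ be a field of characteristic zero, and $\mf g$ the
Kac--Moody algebra over $K$ with $\pair{\alpha_s,\alpha_r^\vee}=a_{rs}$.
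From now on, roots are those of $\mf g$ unless otherwise stated. The
following constructions are standard; compare \cite[Chapter 6]{Ku}.

For $J\subseteq S$, let $\mf u_J$ be the direct product of the root spaces
$\mf g_\beta$ with $\beta>0$ and $\supp\beta\subseteq J$. Let
$U_J=\exp\mf u_J$ be the corresponding pro-unipotent group, and $U=U_S$.
For $J'\subseteq J$, deleting components of the logarithm gives a
homomorphism $U_J\to U_{J'}$, written $u\mapsto u|J'$. Elements
$u_i\in U_{J_i}$ which agree on all $J_i\cap J_j$ can be \emph{glued}:
there is $u\in U$ with $u|J_i=u_i$ for all $i$.

Suppose that $I\subseteq J$ and that $(a_{rs})_{r,s\in I}$ is of finite
type. Let $L_I$ be the simply connected Chevalley group over $K$ with this
Cartan matrix, with maximal torus $T_I$ and Borel subgroup $B_I=T_IU_I$.
The kernel $\mf u_J^I$ of $\mf u_J\to\mf u_I$ is a product of finite
dimensional $L_I$-modules, obtained by fixing the coefficients of the
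simple roots outside $I$. Put
\[ P_{I,J}=\exp(\mf u_J^I)\rtimes L_I. \]
This group contains $U_J$ and the groups $P_{I',J}$ for $I'\subseteq I$.
It maps onto $P_{I,J'}$ for $I\subseteq J'\subseteq J$. We often omit
these projections from formulae, and write $P_r=P_{\{r\},S_r}$.

\subsection{}\label{bruhat}
In $L_r=\SL_2(K)$ put
\[ x_r(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
   n_r=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
   h_r(\zeta)=\begin{pmatrix}\zeta&0\\0&\zeta^{-1}\end{pmatrix}. \]
Let $M_r$ be the set of elements $x_r(a)n_rh_r(\zeta)$. We call $a\in K$
the \emph{position} and $\zeta\in K^*$ the \emph{scale} of such an
element. An element of $P_r$ whose image in $L_r$ is not in $B_r$ is
uniquely a product $gu$ with $g\in M_r$ and $u\in U_{S_r}$.

Let $I$ be pairwise compatible, with $W_I$ finite. Then $W_I$ is the Weyl
group of $L_I$, and the $n_r$ satisfy the braid relations, so define
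elements $n_v$ for $v\in W_I$. If $r_1\cdots r_k$ is a reduced word for
$v$, each element of $M_{r_1}\cdots M_{r_k}$ is uniquely of the form
\begin{equation}\label{eq:nf}
 u\,n_v\,h,\qquad u\in U_I\cap n_vU_I^-n_v^{-1},\quad h\in T_I,
\end{equation}
where $U_I^-$ is opposite to $U_I$. Let $\omega_p$, for $p\in I$, be the
fundamental characters of $T_I$. Deleting the last factor of the product
does not change $\omega_p(h)$ for $p\neq r_k$.

\section{Charts of buildings}

\begin{definition}\label{chart}
A \emph{chart} over $K$ is a set $X$ with a map $\rho\colon X\to W$ for
which $\rho^{-1}(1)$ is a single element, the \emph{base}, together with
the following data. Write $l(e)$, $D(e)$, $d_E(e)$ for the values of $l$,
$D$, $d_E$ at $\rho(e)$. For each $e\in X$ and $r\in D(e)$ there are given
$e^r\in X$, with $\rho(e^r)=\rho(e)r$, and $g_r(e)\in M_r$. We require:
\begin{enumerate}
\item[(i)] If $d\neq e$ and $d^r=e^r$, then $g_r(d)$ and $g_r(e)$ have
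different positions.
\item[(ii)] If $r\neq s$ are in $D(e)$, the two alternating descending
paths of length $m_{rs}$ from $e$ end at the same element. If $r,s$ are
compatible, the products of the $g$'s along these paths, taken from bottom
to top, are equal in $L_{\{r,s\}}$.
\item[(iii)] Every residue whose type is a free pair $\{s,t\}$ is sparse
in the sense of \ref{sparse}, with $m=m_{st}$.
\end{enumerate}
Here $X$ is a chamber system whose $r$-panels are the classes of the
equivalence relation generated by $e\sim e^r$. A residue of rank two is
viewed as a bipartite graph, with panels as vertices and chambers as
edges.

The chart is \emph{full} if the residues in (iii) are generalized
$m_{st}$-gons and all positions occur above each $d\in X$. The last
condition means that for $r\notin D(d)$, every $a\in K$ is the position of
$g_r(e)$ for some $e$ with $e^r=d$.
\end{definition}

For example, $W$ is a chart, with $e^r=er$ and $g_r(e)=n_r$.

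\subsection{}\label{phi}
By (ii) and Matsumoto's theorem, all maximal descending paths from $e$
with letters in a given $I\subseteq S$ have the same end. So each
$I$-residue has a unique element $x$ with no descent in $I$, its
\emph{gate}.

Suppose that $I$ is pairwise compatible and $W_I$ is finite. Then the
product $\phi(e)\in L_I$ of the $g$'s along an ascending path from $x$ to
$e$ is independent of the path. By induction on length,
$e\mapsto\phi(e)B_I$ embeds the residue in the building $L_I/B_I$, taking
the elements with $\rho(e)=\rho(x)v$ into the Bruhat cell of $v$. The
image contains this cell if all positions occur above the elements of
length less than $l(x)+l(v)$.

\begin{lemma}\label{building}
A full chart with base $c$ is a thick building of type $(W,S)$, and
$\rho(e)$ is the Weyl distance $\delta(c,e)$.
\end{lemma}

\begin{proof}
Each $\{r,s\}$-residue is a generalized $m_{rs}$-gon. This follows from
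\ref{phi} for compatible pairs and is assumed for free pairs. If
$m_{rs}=\infty$, the residue is a tree because no element has both
descents. A gallery of reduced type from $c$ ascends at each step, so its
type is a word for $\rho(e)$, where $e$ is its last chamber. We conclude
by Tits' criterion (\cite[Theorem 2]{T2}, \cite[(4.2)]{R2}): a connected
chamber system with these rank two residues is a building if, for some
chamber $c$, any two galleries of reduced type from $c$ to the same
chamber have types representing the same element of $W$.
\end{proof}

\begin{proposition}\label{extend}
A chart $Y$ over $K$ with $|Y|<|K|$ is contained in a full chart over $K$.
\end{proposition}

\begin{proof}
We construct increasing charts $X^n$, with all elements of length at most
$n$, starting with the base. They will have three properties. First, $X^n$
contains the elements of $Y$ of length at most $n$. Second, all positions
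occur above its elements of length less than $n$. Third, a residue of free
type $\{s,t\}$ with gate $x$ is a generalized $m_{st}$-gon if
$l(x)+m_{st}\leq n$.

Suppose that $X^{n-1}$ is constructed. Let $l(w)=n$ and $D=D(w)$, and let
$w_D$ be the longest element of $W_D$. For each $x\in X^{n-1}$ with
$\rho(x)=ww_D$, let $R$ be its $D$-residue in $X^{n-1}$. We adjoin to $R$
elements $e$ with $\rho(e)=w$, including those of $Y$ with $D$-gate $x$.
A residue of free type not contained in $D$ only acquires pendant edges
in this process, so it remains sparse. There are four cases.

\emph{Case 1: $|D|=1$.} Adjoin the elements of $Y$, and one further
element for each missing position.

\emph{Case 2: $D=\{s,t\}$ is a free pair.} Put $m=m_{st}$. Let $\Gamma_0$
be the $D$-residue of $x$ in $Y$, or the single edge $x$ if $x\notin Y$.
By \ref{closure}(c), $\Gamma_0$ lies in a sparse generalized $m$-gon
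$\Gamma$ with all valencies $|K|$. The chambers of $\Gamma$ not opposite
$x$ form a tree isomorphic to $R$. Since $|\Gamma_0|<|K|$, the isomorphism
can be chosen, level by level, to fix the chambers of $\Gamma_0$ in this
tree. Use it to adjoin to $R$ the chambers of $\Gamma$ opposite $x$. Each
outermost panel receives $|K|$ chambers, fewer than $|K|$ of them from
$Y$. So $g_s$ and $g_t$ can be extended to make every position occur
exactly once.

\emph{Case 3: $D$ properly contains a free pair $E$.} By \ref{deep}(b),
$E$ commutes with $D\setminus E$. Let $R'$ and $R''$ be the residues of
$x$ of types $E$ and $D\setminus E$. Descending from $e\in R$ to these
gives a pair $(e',e'')\in R'\times R''$. By \ref{chart}(ii) for commuting
generators, descents and the $g$'s are computed in the relevant factor.
The elements of $R$ with a given value of $\rho$ are parametrized by their
positions along a reduced word. So $R$ is identified with the set of
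pairs of length less than $n$. Adjoin the remaining pairs, with the same
rule for descents and $g$'s. The elements of $Y$ obey this rule too, and
the required properties are inherited from the factors.

\emph{Case 4: $D$ is pairwise compatible and $|D|\geq2$.} By \ref{phi},
$R$ is identified with the set of chambers of $L_D/B_D$ not opposite
$B_D$. Adjoin the opposite chambers. For $d\in R$, let $h(d)$ be the torus
part of $\phi(d)$ in \eqref{eq:nf}. For a new chamber $e=un_{w_D}B_D$,
with $u\in U_D$, define $h(e)\in T_D$ by
\[ \omega_p(h(e))=\omega_p(h(e^r))\qquad(p,r\in D,\ r\neq p). \]
The right side is independent of $r$ by \ref{bruhat}, because $e^r$ and
$e^{s}$ descend to a common chamber using only $r$ and $s$. Put
$\phi(e)=un_{w_D}h(e)$ and $g_r(e)=\phi(e^r)^{-1}\phi(e)$. Then
$g_r(e)\in x_r(K)n_rT_D$, and its torus part is killed by all $\omega_p$
with $p\neq r$. So $g_r(e)\in M_r$. Each position occurs once, and
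\ref{chart}(ii) holds by construction. For elements of $Y$ these formulae
recover the given data, again by \ref{bruhat}.

The union of the $X^n$ is the required chart.
\end{proof}

\subsection{}\label{rescale}
Let $X$ be a chart. Suppose given functions
$\lambda_s,\mu_s\colon X\to K^*$ for $s\in S$, such that $\lambda_s$ is
constant on residues of type $S\setminus\{s\}$ and $\mu_s$ is constant on
residues of type $S_s$. Put $\chi_s=\mu_s\prod_{r\in S}\lambda_r^{a_{rs}}$.
To \emph{rescale} $X$, replace the position and scale $(a,\zeta)$ of each
$g_s(e)$ by
\[ \Bigl(\frac{a}{\chi_s(e^s)},\
   \zeta\,\chi_s(e^s)\frac{\lambda_s(e)}{\lambda_s(e^s)}\Bigr). \]

The result is a chart, which is full if $X$ is. Only \ref{chart}(ii) needs
checking. On a residue of compatible type $I=\{s,t\}$, the functions
$\kappa_r=\mu_r\prod_{p\notin I}\lambda_p^{a_{pr}}$, for $r\in I$, are
constant. Let $\nu$ be the diagonal automorphism of $L_I$ with
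$\nu(x_r(a))=x_r(a/\kappa_r)$, and put
$h(e)=h_s(\lambda_s(e))h_t(\lambda_t(e))$. The new $g_r(e)$ is
$h(e^r)^{-1}\nu(g_r(e))h(e)$, so equal products remain equal.

\begin{lemma}\label{torus}
Let $X$ be a full chart, and $\Sigma$ an apartment through the base on
which all positions are zero. Then $X$ can be rescaled so that
$g_r(e)=n_r$ for all $e\in\Sigma$ and $r\in D(e)$.
\end{lemma}

\begin{proof}
Identify $\Sigma$ with $W$. A residue of $X$ meets $\Sigma$ in at most one
residue of $\Sigma$, so it suffices to define $\lambda_s,\mu_s$ on $W$.
Suppose that all scales at elements shorter than $w$ have been made equal
to $1$. Let $\zeta_s$ be the scale of $g_s(w)$.

If $s\neq t$ in $D(w)$ are compatible, \ref{chart}(ii) gives
$h_s(\zeta_s)=h_t(\zeta_t)$, so $\zeta_s=\zeta_t=1$. By \ref{deep}(b),
this deals with $w$ unless $D(w)$ is a singleton or a free pair.

If $D(w)=\{s\}$, then $w$ is the shortest element of
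$wW_{S\setminus\{s\}}$. Choose $\lambda_s$ on this coset to make
$\zeta_s=1$.

If $D(w)=\{s,t\}$ is free, it is deep at $ws$. A descent of $ws$ other
than $t$ would commute with $s$ and $t$, so would be a descent of $w$.
Hence $D(ws)=\{t\}$, and $ws$ is the shortest element of $wsW_{S_s}$.
Choose $\mu_s$ on this coset to make $\zeta_s=1$, and similarly for $t$.

Each of these choices changes just one scale at elements of length at
most $l(w)$, and no value of $\lambda_s$ or $\mu_s$ is chosen twice.
\end{proof}

\section{Comparison of charts and amalgamation}

\subsection{}\label{cocycle}
Let $X$ be a full chart. For chambers $d,e$ in an $r$-panel with gate $x$,
put $\gamma_r(d,e)=g_r(d)^{-1}g_r(e)$, where $g_r(x)$ is read as $1$. By
\ref{phi}, if $I$ is compatible with $|I|\leq2$, the product
$\gamma(d,e)\in L_I$ of these elements along an $I$-gallery depends only
on its ends. Moreover $e\mapsto\gamma(d,e)B_I$ is an isomorphism from the
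$I$-residue of $d$ to $L_I/B_I$. In particular, $\gamma_r$ takes equal
values on opposite sides of a square of type $\{r,p\}$ when $m_{rp}=2$.

Fix any apartment $\Sigma$ of $X$ and any chamber $c\in\Sigma$. Until
\ref{amalg} we retain only the $\gamma_r$ from the given chart, and
\emph{the symbols $l(e)$, $D(e)$, $d_E(e)$, $e^r$ and the word gate refer
to $c$}. A set of chambers is \emph{lower} if it is closed under all
$e\mapsto e^r$.

A \emph{gauge} on a lower set $H$ is a map $u\colon H\to U$ such that
\begin{equation}\label{eq:gauge}
 u(e^r)^{-1}\gamma_r(e^r,e)\,u(e)\in M_r\quad\text{in }P_r
 \qquad(e\in H,\ r\in D(e)).
\end{equation}
If $H=X$, the elements \eqref{eq:gauge} make $X$ a full chart with base
$c$. Indeed, on each panel their positions are translates of those of the
points $\gamma_r(e^r,e)B_r$, and both products in \ref{chart}(ii) equal
$u(x)^{-1}\gamma(x,e)u(e)$ in $P_{\{r,s\},S_r\cap S_s}$, where $x$ is the
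gate.

By \ref{bruhat}, condition \eqref{eq:gauge} has the form
$u(e)|S_r=\tau_{e,r}(u(e^r)|S_r)$ for a map
$\tau_{e,r}\colon U_{S_r}\to U_{S_r}$. This induces a map $U_J\to U_J$
whenever $r\in J\subseteq S_r$.

\begin{lemma}\label{transport}
Let $r\neq s$ in $D(e)$ be compatible, and put $J=S_r\cap S_s$. The
composites of the maps $\tau$ along the two minimal galleries to $e$ from
the gate $x$ of its $\{r,s\}$-residue agree on $U_J$.
\end{lemma}

\begin{proof}
Put $I=\{r,s\}$. If either composite sends $u$ to $u'$, then
$u^{-1}\gamma(x,e)u'$ lies in the subset $U_In_{w_I}T_I$ of $P_{I,J}$.
This determines $u'\in U_J$, by uniqueness in the Bruhat decomposition.
\end{proof}

\begin{proposition}\label{thin}
There is a gauge on $\Sigma$ for which all the elements \eqref{eq:gauge}
have position zero.
\end{proposition}

\begin{proof}
For $e\in\Sigma$, let $er$ be the other chamber of $\Sigma$ in its
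$r$-panel. In this proof $I$ denotes a compatible set of one or two
generators.

The isomorphism $d\mapsto\gamma(e,d)B_I$ takes the part of $\Sigma$ in the
$I$-residue of $e$ to an apartment through $B_I$. This is the image of the
standard apartment under a unique $u_I(e)\in U_I$. We have
$u_I(e)|\{r\}=u_{\{r\}}(e)$ for $r\in I$, so the $u_I(e)$ can be glued to
some $u(e)\in U$. In $P_r$, write
\begin{equation}\label{eq:vN}
 u(e)^{-1}\gamma_r(e,er)u(er)=v(e,r)N(e,r),\qquad
 v(e,r)\in\exp\mf u_{S_r}^{\{r\}},\quad N(e,r)\in L_r.
\end{equation}
If $r\in I$, the image of this element in $L_I$ preserves the standard
apartment and takes $B_I$ to $n_rB_I$. If $r\notin I$ commutes with $I$,
then $u_I(e)=u_I(er)$. Therefore:
\begin{enumerate}
\item[(A)] $N(e,r)\in n_rT_r$, and $v(e,r)|I=1$ if $r$ lies in $I$ or
commutes with $I$.
\end{enumerate}
It remains to make all the $v(e,r)$ trivial.

For a positive root $\beta$ with support not contained in $I$, let
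$|\beta|_I$ be the greatest height in its $W_I$-orbit. Since
$|\beta+\beta'|_I>|\beta|_I$, the roots with $|\beta|_I\geq h$ give an
ideal of $\mf u_S^I$ which is abelian modulo the ideal given by
$|\beta|_I>h$. Assume (A) and the following condition, which is vacuous
for $h=1$:
\begin{enumerate}
\item[(B$_h$)] No $\log v(e,r)$ has a non-zero component at a root $\beta$
with $|\beta|_{\{r\}}<h$.
\end{enumerate}
We shall obtain (B$_{h+1}$) by replacing $u(e)$ with $u(e)\exp\xi(e)$,
where $\xi(e)$ involves only roots of height $h$ whose supports have at
least three elements. This preserves (A) and the $N(e,r)$. The successive
replacements converge in $U$, and their limit is the required gauge.

Interchanging $e$ and $er$ inverts \eqref{eq:vN}. So it is enough to kill
the component $\kappa(e,r)$ of $\log v(e,r)$ at $\beta$ whenever $\beta$
has height $h$ and $r$ belongs to
\[ F=\{r\in S\mid\supp\beta\subseteq S_r,\
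      \pair{\beta,\alpha_r^\vee}\geq0\}. \]
Each $r\in F$ lies in $\supp\beta$ or commutes with it. By (A) we may
therefore fix $\beta$ with $|\supp\beta|\geq3$. For $r\in F$ define an
affine map $\psi_{e,r}$ of $\mf g_\beta$ by
\[ \psi_{e,r}(\xi)=\begin{cases}
 \kappa(e,r)+\Ad N(e,r)\,\xi,&\pair{\beta,\alpha_r^\vee}=0,\\
 \kappa(e,r),&\pair{\beta,\alpha_r^\vee}>0.\end{cases} \]
The new $v(e,r)$ is $\exp(-\xi(e))\,v(e,r)\exp(\Ad N(e,r)\,\xi(er))$. So
we have to solve
\begin{equation}\label{eq:psi}
 \xi_\beta(e)=\psi_{e,r}(\xi_\beta(er))\qquad(e\in\Sigma,\ r\in F).
\end{equation}

We claim that for $r\neq s$ in $F$ with $m=m_{rs}$ finite,
\begin{equation}\label{eq:braid}
 \psi_{e,r}\psi_{er,s}\cdots=\psi_{e,s}\psi_{es,r}\cdots
 \qquad(m\text{ factors on each side}).
\end{equation}
Suppose first that $I=\{r,s\}$ is compatible. The products of the elements
\eqref{eq:vN} along the two galleries are equal in $P_{I,S_r\cap S_s}$.
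Write one of them as
\[ v_1N_1\cdots v_mN_m=\Bigl(\prod_{j=1}^m N'_{j-1}v_j(N'_{j-1})^{-1}
   \Bigr)N'_m,\qquad N'_j=N_1\cdots N_j, \]
and let $y_j\in W_I$ be the image of $N'_j$. By (A) and (B$_h$), the
factors in parentheses involve only roots with $|\cdot|_I\geq h$, so the
$\beta$-components of their logarithms add. As $\beta$ is dominant for
$I$, it is the only root of height $h$ in its orbit, and its stabilizer in
$W_I$ is a standard parabolic subgroup. So the $j$th factor contributes
only if $y_{j-1}$ fixes $\beta$. The total is then the value at $0$ of the
corresponding side of \eqref{eq:braid}. The linear parts of the two sides
are both zero or both $\Ad N'_m$. This proves the claim for compatible
pairs.

If $r,s$ are incompatible, neither lies in $J=\supp\beta$, so both commute
with $J$. Then $L_r$ and $L_s$ act trivially on $\mf u_J$, and
$v(e,p)|J=(u(e)^{-1}u(ep))|J$ for $p=r,s$. The products of these along
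the two galleries agree, and taking $\beta$-components gives
\eqref{eq:braid} again.

If some $r\in F$ has $\pair{\beta,\alpha_r^\vee}>0$, then
$r\in\supp\beta$, so $r$ is compatible with all of $F$. By
\eqref{eq:braid}, $\xi_\beta(e)=\kappa(e,r)$ solves \eqref{eq:psi}.
Otherwise $\psi_{er,r}=\psi_{e,r}^{-1}$ for all $r\in F$. Then
\eqref{eq:braid} allows us to choose $\xi_\beta$ at one chamber of each
$F$-residue of $\Sigma$ and to propagate it by \eqref{eq:psi}.
\end{proof}

\subsection{}\label{elem}
We next describe the linear equations which arise in extending a gauge.
Let $V(j)$ be the irreducible $\SL_2$-module of dimension $j+1$, and
$\ell\colon V(j)\to K$ the coefficient of a lowest weight vector. Let $R$
be a residue of $X$ of free type $E=\{s,t\}$. For a function
$\xi\colon R\to V(j_s)\otimes V(j_t)$, consider the two families of
equations
\begin{align*}
 (1\otimes\ell)\xi(e^s)&=\gamma_s(e^s,e)(1\otimes\ell)\xi(e)
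   &&(s\in D(e)),\\
 (\ell\otimes1)\xi(e^t)&=\gamma_t(e^t,e)(\ell\otimes1)\xi(e)
   &&(t\in D(e)).
\end{align*}
An \emph{elementary system} on $R$ consists of both, one or neither of
these families. If both are present and $m_{st}=5$, we require $j_s,j_t$
to be both zero or both positive. Put
$R^0=\{e\in R\mid d_E(e)<\theta_E\}$.

More generally, let $R=R_1\times\cdots\times R_k$ be a residue whose type
is a union of disjoint commuting free pairs $E_1,\ldots,E_k$, the $R_i$
being the $E_i$-residues of its gate $x$. Its \emph{zone} is
$\Omega=\prod_i(R_i\setminus R_i^0)$. Elementary systems on the $R_i$
have a tensor product. Its unknown is a function on $R$ with values in the
tensor product of the $k$ spaces, and the $i$th system is imposed in the
$i$th variable and $i$th tensor factor.

\begin{lemma}\label{linear}
For a tensor product of elementary systems on $R$, every solution on
$(R\setminus\Omega)\cup(\Sigma\cap R)$ extends to a solution on $R$.
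\end{lemma}

\begin{proof}
First let $k=1$, and let $Z$ be $\{x\}$ or an apartment of $R$ through
$x$. We show that solutions extend from $R^0\cup Z$ to $R$. If at most one
family is present, each chamber is subject to at most one equation from
below, and we extend by induction on length. If both are present and
$j_s=j_t=0$, solutions are constant.

In the remaining case, attach to each $r$-panel $P$ of $R$ an unknown
$y_P\in V(j_r)$, representing the relevant projection of $\xi$ at the gate
$x_P$ of $P$. A family $(y_P)$ comes from a solution if and only if
\begin{equation}\label{eq:edge}
 \ell(\gamma_s(e,x_P)y_P)=\ell(\gamma_t(e,x_Q)y_Q)
\end{equation}
for each chamber $e$, with $s$-panel $P$ and $t$-panel $Q$. Indeed,
$\xi(e)$ can then be taken to be any tensor with the two prescribed
projections.

The $y_P$ are given for the panels meeting $R^0\cup Z$. The other panels
are the movable vertices of \ref{count}, with $\theta=\theta_{E_1}$. A
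chamber with no movable panel lies in $R^0\cup Z$, so \eqref{eq:edge}
holds there. For an $r$-panel $P$, the forms $\ell\circ\gamma_r(e,x_P)$,
with $e\in P$, are evaluations of binary forms of degree $j_r$ at distinct
points of the projective line. Any $j_r+1$ of them are linearly
independent. By Lemma \ref{count}, the homogeneous parts of the remaining
equations \eqref{eq:edge}, as linear forms in the movable unknowns, are
therefore linearly independent. So these equations have a solution.

Now let $k$ be arbitrary. If $\Sigma$ meets $R$, it contains $x$, and
$\Sigma\cap R=\prod Z_i$ for apartments $Z_i$ of $R_i$. Otherwise put
$Z_i=\{x\}$. For $Y\subseteq R_i$ closed under descents in $E_i$, let
$C_i(Y)$ be the vector space generated by the coordinates of the $\xi(e)$,
for $e\in Y$, subject to the equations of the $i$th system on $Y$. The
solutions of the tensor product system on $\prod Y_i$ are the linear forms
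on $\bigotimes C_i(Y_i)$.

Chambers of $R_i^0$ have at most one descent in $E_i$. So solutions extend
from $R_i^0\cap Z_i$ to $R_i^0$, and from $Z_i$ to $R_i^0\cup Z_i$. By the
case $k=1$, the spaces $C_i(Y)$ for these four sets $Y$ all embed in
$C_i(R_i)$. Also $C_i(R_i^0\cup Z_i)$ is the pushout of $C_i(R_i^0)$ and
$C_i(Z_i)$ over $C_i(R_i^0\cap Z_i)$. Hence $C_i(R_i)$ has a basis
containing bases of these three subspaces, the third basis being the
intersection of the first two.

The given solution is defined on $\prod Z_i$ and on the $k$ products
$R_1\times\cdots\times R_i^0\times\cdots\times R_k$. These products
correspond to subsets of the tensor product basis, compatibly with
pairwise intersections. So the solution gives a well-defined function on
the union of these subsets. Extend it by zero to the whole basis.
\end{proof}

\begin{proposition}\label{thick}
Every gauge on $\Sigma$ extends to a gauge on $X$.
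\end{proposition}

\begin{proof}
Define the \emph{level} of a chamber by
\[ f(e)=l(e)-\sum_{E\text{ free}}\max(d_E(e)-\theta_E,0). \]
Let $E_1,\ldots,E_k$ be the free pairs which are deep at a given chamber;
they are disjoint and commute, by \ref{deep}(c). Let $E$ be their union,
and $R$ the $E$-residue of the chamber, with gate $x$ and zone $\Omega$.
The depth for a free pair commuting with $E$ is constant on $R$, so the
same pairs are deep at all chambers of $\Omega$. The zones obtained in
this way therefore partition $X$.

Put $D_0=D(e)\setminus E$ for $e\in\Omega$. By \ref{deep}(b), $D_0$
commutes with $E$. So it is independent of $e$, and its elements are
descents of every chamber of $R$. It contains no free pair, so is pairwise
compatible. For all $e\in R$,
\[ f(e)\leq l(x)+\sum_i\min(d_{E_i}(e),\theta_{E_i}), \]
and $f$ has the constant value $n=l(x)+\sum_i\theta_{E_i}$ on $\Omega$.
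Thus $f<n$ on $R\setminus\Omega$. The same estimate gives $f(e^z)<n$ for
$e\in R$ and $z\in D_0$. It follows that the sets
$H_n=\Sigma\cup\{e\mid f(e)<n\}$ are lower. It also follows that it
suffices to extend a gauge $u$ from $H_n$ across each zone $\Omega$ of
level $n$ separately.

For $z\in D_0$ and $e\in R$, put $u_z(e)=\tau_{e,z}(u(e^z))\in U_{S_z}$.
By Lemma \ref{transport}, $u_z$ and $u_{z'}$ agree on $S_z\cap S_{z'}$.
By the same lemma for the commuting pair $\{r,z\}$, the function $u_z$
satisfies \eqref{eq:gauge} for $r\in E$, in $P_{\{r\},S_r\cap S_z}$. On
$R\cap H_n$ we have $u_z=u|S_z$. We must extend $u$ to $R$ so that
$u|S_z=u_z$ for $z\in D_0$ and \eqref{eq:gauge} holds for $r\in E$. If
$k=0$, this is just gluing.

Let $k\geq1$. The Cartan matrix is diagonal on $E$, so we can write
uniquely
\[ u(e)=\exp(\xi(e))\prod_{r\in E}x_r(b_r(e)),\qquad
   \xi(e)\in\mf u_S^E,\quad b_r(e)\in K. \]
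For $r\in E\cap D(e)$, condition \eqref{eq:gauge} is equivalent to the
following three conditions:
\begin{gather}
 \gamma_r(e^r,e)x_r(b_r(e))\in M_r,\label{eq:b1}\\
 b_p(e)=b_p(e^r)\quad\text{for $p\in E$ outside the pair $E_i$
   containing $r$},\label{eq:b2}\\
 \xi(e^r)|S_r=\Ad\gamma_r(e^r,e)\,(\xi(e)|S_r).\label{eq:xi}
\end{gather}

If $D_0\neq\emptyset$, take the $b_r$ from any $u_z$; note that
$E\subseteq S_z$. Otherwise, for $r\in E_i$, extend $b_r$ over $R_i$ by
\eqref{eq:b1} where $r$ is a descent and arbitrarily elsewhere, and let it
depend only on the $i$th coordinate. This satisfies \eqref{eq:b1} and
\eqref{eq:b2}, and agrees with the given values by \eqref{eq:b2}.

It remains to define $\xi$. For a non-zero $\beta$ in the non-negative
integer span of the simple roots outside $E$, let $N_\beta$ be the sum of
the root spaces whose part outside $E$ is $\beta$. Then
$\mf u_S^E=\prod N_\beta$, and \eqref{eq:xi} decomposes accordingly. If
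$\supp\beta\subseteq S_z$ for some $z\in D_0$, take the
$N_\beta$-component of $\xi$ from $u_z$. This ensures that $u|S_z=u_z$.

For any other $\beta$, put $q_r=-\pair{\beta,\alpha_r^\vee}$ for $r\in E$.
Decompose $N_\beta$ under $L_E=\prod_{r\in E}L_r$ into irreducible
summands $\bigotimes_rV(j_r)$. The $\alpha_r^\vee$-weights of $N_\beta$
are at least $-q_r$, so $j_r\leq q_r$. Let $E_i=\{s,t\}$. On $N_\beta$,
restriction to $S_s$ is zero if $\supp\beta\not\subseteq S_s$, and is
otherwise the projection to the $\alpha_t^\vee$-weight space of weight
$-q_t$. So on a given summand, the equations \eqref{eq:xi} for $r=s$ are
the first family in \ref{elem} if $\supp\beta\subseteq S_s$ and $j_t=q_t$,
and are void otherwise. The same holds with $s,t$ interchanged.

Suppose that both families are present and $m_{st}=5$. Each element of
$\supp\beta$ is then compatible with $s$ and $t$. Since $[3,5]$, $[4,5]$
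and $[6,5]$ are excluded, it commutes with both or with neither. So
$j_s=q_s$ and $j_t=q_t$ are both zero or both positive.

Finally, for $r\in E_i$ the element $\gamma_r(e^r,e)$ depends only on the
$i$th coordinate of $e$, by \ref{cocycle}. Thus on each summand
\eqref{eq:xi} is a tensor product of elementary systems, and Lemma
\ref{linear} provides the extension.
\end{proof}

\begin{theorem}\label{amalg}
Let $\mc C$ be the class of buildings of type $(W,S)$ which admit a full
chart over some field of characteristic zero. Then $\mc C$ is non-empty.
Given $X_1,X_2\in\mc C$ and isometric embeddings $\sigma_i\colon W\to X_i$,
there are $X\in\mc C$ and isometric embeddings $\iota_i\colon X_i\to X$
with $\iota_1\sigma_1=\iota_2\sigma_2$.
\end{theorem}

\begin{proof}
For the first assertion, apply \ref{extend} and \ref{building} to the
chart $W$ over $\mathbb C$.

By \ref{thin}, \ref{thick} and \ref{torus}, $X_i$ has a full chart with
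base $\sigma_i(1)$ in which $g_r(\sigma_i(w))=n_r$ for all $r\in D(w)$.
Embed the two fields in a field $K_0$. Let $K$ be a field, of cardinality
greater than $|X_1|$ and $|X_2|$, containing the group algebra of the
additive group $\mathbb R$ over $K_0$. Write $y^t$, for $t\in\mathbb R$,
for the standard basis of this algebra. Regard the $X_i$ as charts over
$K$.

Put $\hat a_{rs}=a_{rs}$ if $r,s$ are compatible, and
$\hat a_{rs}=-2\cos(\pi/m_{rs})$ otherwise. Choose a real vector space $V$
with independent vectors $\hat\alpha_s$ and independent linear forms
$\hat\alpha_r^\vee$ such that
$\pair{\hat\alpha_s,\hat\alpha_r^\vee}=\hat a_{rs}$. By
\cite[2.3 and 2.5]{Dy}, the associated reflections define an action of
$W$, in which each $w\hat\alpha_s$ is a combination of the $\hat\alpha_r$
with coefficients of one sign. So $\eta(w\hat\alpha_s)\neq0$, where $\eta$
is a linear form with all $\eta(\hat\alpha_r)=1$.

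Choose vectors $\varpi_s\in V$ dual to the $\hat\alpha_r^\vee$. The vector
$\pi_s=\hat\alpha_s-\sum_ra_{rs}\varpi_r$ is fixed by every $r\in S_s$.
We may therefore rescale $X_2$ by functions satisfying
\[ \lambda_s(\sigma_2(w))=y^{\eta(w\varpi_s)},\qquad
   \mu_s(\sigma_2(w))=y^{\eta(w\pi_s)}. \]
Then $\chi_s(\sigma_2(w))=y^{\eta(w\hat\alpha_s)}\notin K_0$. Since
$s\varpi_s=\varpi_s-\hat\alpha_s$, the rescaling leaves the chart on
$\sigma_2(W)$ unchanged.

Glue $X_1$ to the rescaled $X_2$ by identifying $\sigma_1(w)$ with
$\sigma_2(w)$ for all $w$. The result is a chart. Indeed, in a panel
meeting the common apartment, the non-zero positions coming from $X_1$ lie
in $K_0$ and those from $X_2$ do not; this gives \ref{chart}(i). Condition
(ii) is inherited. A residue of free type is either a residue of one
$X_i$, or the union of two such along an apartment, so (iii) follows from
\ref{closure}(b). By \ref{extend}, this chart lies in a full chart $X$.
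The inclusions $X_i\to X$ preserve galleries of reduced type, so are
isometric.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (b) follows from Theorem \ref{amalg} and Proposition \ref{homog}. The
group in (b) acts strongly transitively on a thick building, so it has a
Tits system with Weyl group $(W,S)$ by \cite[Theorem 6.56]{AB}. This
proves (a) for finite $S$.

For arbitrary $S$, choose a Tits system $(G_J,B_J,N_J)$ with Weyl group
$(W_J,J)$ for each finite $J\subseteq S$. Form the ultraproduct
$(G^*,B,N^*)$ over an ultrafilter containing each of the sets
$\{J\mid s\in J\}$. Then $W$ embeds in $N^*/(B\cap N^*)$; let $N$ be its
inverse image. The relations $sBw\subseteq BwB\cup BswB$ and
$sBs\not\subseteq B$ hold for $s\in S$ and $w\in W$, because they hold for
almost all $J$. So $(B,N)$ is a Tits system with Weyl group $(W,S)$ in the
group $BNB$. \qed

\begin{remark}\label{rem}
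The conclusions of Theorem \ref{main} also hold, without $(*)$, if no three
elements of $S$ generate an irreducible finite group. In that case,
redefine ``compatible'' to mean ``commuting'', so that the Cartan matrix
is diagonal. Case 3 of \ref{extend} applies by hypothesis. In \ref{torus},
a descent of $ws$ in $S_s$ would be a descent of $w$, which is all that is
needed. Lemma \ref{transport} holds for free pairs too, both composites
being the identity, so a gauge extends one chamber at a time by gluing.
This replaces \ref{thick}, and the rest of the proof is unchanged. In
particular, $H_3$ is the only Coxeter system of rank three which is not a
Weyl group.
\end{remark}

\begin{question}
Is every Coxeter system with no subgraph $H_3$ the Weyl group of a Tits
system? The graphs $[5,5]$, $[7,5]$ and $[7,7]$ were excluded only to keep
the zones disjoint. For $[3,7]$, $[4,5]$ and $[6,5]$, the count in
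\ref{count} is too weak for the equations which arise.
\end{question}

\appendix
\section{Sparse graphs}

\subsection{}\label{sparse}
Fix $m\geq3$. Following \cite{Te}, put $\epsilon(B)=(m-1)v-(m-2)e$ for a
finite graph $B$ with $v$ vertices and $e$ edges. A cycle of length $k$
has $\epsilon=k$, a forest with $k$ components has $\epsilon=(m-1)k+e$,
and attaching a pendant edge increases $\epsilon$ by $1$.

Call a bipartite graph \emph{sparse} if each finite subgraph $B$
containing a cycle has $\epsilon(B)\geq2m$, with equality only if $B$ is a
$2m$-cycle. Sparse graphs have girth at least $2m$. Sparsity is preserved
by attaching pendant edges and by unions of chains.

\begin{lemma}\label{closure}
\begin{enumerate}
\item[(a)] Joining two vertices at distance $m+1$ in a sparse graph by a
new path of length $m-1$ gives a sparse graph.
\item[(b)] The union of two sparse graphs along a common $2m$-cycle $Z$ is
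sparse.
\item[(c)] For an infinite cardinal $\kappa$, a connected sparse graph of
size at most $\kappa$ lies in a sparse generalized $m$-gon with all
valencies $\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) and (b), let $B$ be a finite subgraph containing a cycle.

For (a), let $B'$ be the part of $B$ in the old graph. If $B$ does not
contain the whole new path, it arises from $B'$ by adding isolated
vertices and pendant edges, and we are done. Otherwise
$\epsilon(B)=\epsilon(B')$. If $B'$ contains a cycle, then
$\epsilon(B')>2m$, since a $2m$-cycle cannot contain both ends of the new
path. If $B'$ is a forest, it contains a path of length at least $m+1$
between those ends. Then $\epsilon(B')\geq2m$, with equality only if $B$
is a $2m$-cycle.

For (b), let $B_1,B_2$ be the parts of $B$ in the two graphs, and
$B_0=B\cap Z$. We may assume that neither $B_1$ nor $B_2$ lies in $Z$.
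Then
\[ \epsilon(B_i)-\epsilon(B_0)=\epsilon(B_i\cup Z)-\epsilon(Z)\geq1,
 \qquad \epsilon(B)=\epsilon(B_1)+\epsilon(B_2)-\epsilon(B_0). \]
If $B_1$ or $B_2$ contains a cycle, it follows that $\epsilon(B)>2m$. If
both are forests, $B_0$ has at least two components, so
$\epsilon(B)\geq\epsilon(B_0)+2\geq2m$. Equality forces $B_0$ to consist
of two vertices, joined by a path in each $B_i$, and
$\epsilon(B_i)=2m-1$. These paths have length at least $m$ by the girth
condition. So each $B_i$ is a path of length $m$, and $B$ is a
$2m$-cycle.

For (c), repeat the following step countably many times. Attach $\kappa$
pendant edges at each vertex. Then run through a well-ordering of the
existing pairs of vertices, applying (a) to each pair which is at distance
$m+1$ when its turn comes. The union is connected and sparse, has
valencies $\kappa$, and has no two vertices at distance $m+1$. So it is a
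generalized $m$-gon.
\end{proof}

Let $x$ be an edge of a generalized $m$-gon. The \emph{height} of a vertex
is its distance to the nearer end of $x$, and is at most $m-1$. A vertex
of positive height has a unique edge leading down. The ends of any edge
other than $x$ have consecutive heights, or both have height $m-1$.

\begin{lemma}\label{count}
Let $\Gamma$ be a sparse generalized $m$-gon with vertex types $s,t$, and
let $Z$ be an edge $x$ or a $2m$-cycle through $x$. Let $\theta\geq3$ and
$j_s,j_t\geq0$ be integers such that either
\begin{enumerate}
\item[(i)] $j_s$ and $j_t$ are positive, and $m\geq\theta+2$; or
\item[(ii)] exactly one of $j_s,j_t$ is positive, and $m\geq\theta+4$.
\end{enumerate}
Call a vertex \emph{movable} if it has height at least $\theta$ and is not
in $Z$. Let $F$ be a non-empty finite set of edges, each with a movable
end. Then some movable vertex, of type $r$ say, lies on at least one and
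at most $j_r+1$ edges of $F$.
\end{lemma}

\begin{proof}
Suppose not, and let $A$ be the set of movable ends of edges of $F$. Call
an edge of $F$ a \emph{tail} if it has an end outside $A\cup Z$. A tail is
the edge leading down from a vertex of height $\theta$. Let $B$ be the
union of $Z$, $F$ and the paths leading down from the tails to $Z$. Each
such path has at most $\theta-1$ vertices outside $Z$, and each of these,
with its downward edge, contributes $1$ to $\epsilon(B)$. Give each tail
the mass $m-1-\theta$, and each other edge of $F$ the mass $m-2$. Then
\[ \epsilon(B)-\epsilon(Z)\leq(m-1)|A|-(\text{total mass}). \]
The left side is positive by sparsity, since $B$ is connected and properly
contains $Z$. We obtain a contradiction by sharing out the mass so that
each vertex of $A$ receives at least $m-1$. An edge with just one end in
$A$ gives all its mass to that end.

In case (i), divide the other masses equally. A vertex of $A$ lies on at
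least three edges of $F$, at most one of them a tail. So it receives at
least $1+2\cdot(m-2)/2=m-1$.

In case (ii), call the vertices of type $r$ \emph{points} if $j_r=0$, and
\emph{lines} otherwise. A point of $A$ lies on at least two edges of $F$,
and a line of $A$ on at least three. An edge with both ends in $A$ gives
$(m-1)/2$ to its point, except that an edge leading up from a point of
height $\theta$ gives it $\max(\theta,(m-1)/2)$. The remainder goes to the
line.

A point with a tail receives at least $(m-1-\theta)+\theta$, and any other
point at least $2\cdot(m-1)/2$. A line receives at least $(m-3)/2$ from
each of its edges, except possibly from its downward edge. It receives at
least $2$ from every edge, since $m\geq\theta+4\geq7$. So it receives at
least $2+(m-3)$ in all.
\end{proof}

\section{Amalgamation and transitivity}

\begin{proposition}\label{homog}
Let $(W,S)$ be any Coxeter system of finite rank. Let $\mc C$ be a
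non-empty class of thick buildings of type $(W,S)$ with the amalgamation
property stated in \ref{amalg}. Then there is a thick building $\Delta$ of
type $(W,S)$ whose type-preserving automorphism group is transitive on the
isometric embeddings $W\to\Delta$.
\end{proposition}

\begin{proof}
Regard buildings as structures with one binary relation $\delta(d,e)=w$
for each $w\in W$. Let $\mc T$ be the set of first order sentences true in
all members of $\mc C$, and $\mc K$ the class of substructures of models
of $\mc T$. An \emph{apartment} of $M\in\mc K$ will mean an embedding
$W\to M$.

Two members of $\mc K$ can be amalgamated in $\mc K$ along any two
apartments. To see this, note that each finite substructure of a member of
$\mc K$ embeds in a member of $\mc C$. Also, an isometric map from a
subset of $W$ to a building extends to $W$ \cite[Theorem 5.73]{AB}. So the
hypothesis on $\mc C$ shows that every finite part of the required diagram
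is consistent with $\mc T$, and the compactness theorem applies.

Call $M\in\mc K$ \emph{closed} if it is existentially closed in $\mc K$.
We use the following standard facts \cite[Chapter 8]{Ho}. Each member of
$\mc K$ embeds in a closed one. Unions of chains of closed structures are
closed. Two extensions in $\mc K$ of a closed structure can be amalgamated
over it. Closed structures satisfy the $\forall\exists$ sentences of
$\mc T$. The Weyl distance axioms and thickness are of this form. So in a
closed structure, ``$\delta(d,e)=w$ for some $w$'' is an equivalence
relation whose classes are thick buildings of type $(W,S)$.

A \emph{move} of a closed structure $M$ is an isomorphism between the
images of two apartments, or between two closed substructures.
Amalgamating $M$ with itself along a move $p$ gives a closed
$M'\supseteq M$ and a move of $M'$ which extends $p$ and has domain $M$.
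The same applies to the inverse of a move. By transfinite iteration, any
set of moves of $M$ can be extended to moves of a single closed extension,
with domains and ranges containing $M$.

Construct in this way a chain of closed structures $M_i$, for
$i<\omega_1$, taking unions at limit ordinals. When a pair of apartments
$\sigma,\sigma'$ first appears, introduce the move $\sigma'\sigma^{-1}$.
In passing from $M_i$ to $M_{i+1}$, extend all the moves introduced so far
so that their domains and ranges contain $M_i$. These moves become
automorphisms of $M=\bigcup M_i$. Since $W$ is countable, each apartment
of $M$ lies in some $M_i$. So the automorphism group of $M$ is transitive
on apartments, and any one of the buildings making up $M$ will serve as
$\Delta$.
\end{proof}

\end{document}
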